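\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\Vol}{\operatorname{Vol}}\newcommand{\TV}{\operatorname{TV}}
\newcommand{\tr}{\operatorname{tr}}\newcommand{\bF}{\mathbf F}
\newcommand{\cA}{\mathcal A}\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}\newcommand{\cX}{\mathcal X}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}
\begin{document}
\title[The volume conjecture for fibered manifolds with a reflection]
{The Chen--Yang volume conjecture for fibered three-manifolds with a reflection}
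\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove the Chen--Yang volume conjecture for every closed hyperbolic three-manifold that fibers over the circle and has a reflection.
We also prove it for the quotient by the reflection, which has totally geodesic boundary.
The main step holds for all closed fibered hyperbolic manifolds: the Reshetikhin--Turaev invariant grows at the rate given by the volume as soon as it does so with some fixed link, null-homologous modulo two, inserted.
\end{abstract}
\maketitle

\section{Introduction}
Let $L$ be a framed link in a closed oriented three-manifold $M$.
For odd $r$, let $Z_r(M,L)$ be its $\mathrm{SO}(3)$ Reshetikhin--Turaev invariant at $A=e^{\pi i/r}$, with $L$ colored by the two-dimensional representation.
We normalize it so that the invariant of a mapping torus is a trace \cite{BHMV}, and put $Z_r(M):=Z_r(M,\emptyset)$.

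Let $\TV_r$ be the $\mathrm{SO}(3)$ Turaev--Viro invariant at the same root.
Up to factors of polynomial size, $\TV_r(M)=|Z_r(M)|^2$, and $\TV_r(N)=Z_r(DN)$ for a manifold $N$ with boundary and orientable double $DN$ \cite{BP,DKY}.
Q.~Chen and T.~Yang \cite{CY} proposed the following; their normalization differs from ours by a constant \cite{DKY}.
\begin{conj}\label{conj}
If $N$ is a hyperbolic three-manifold that is closed, cusped, or has totally geodesic boundary, then
\[
\lim_{r\to\infty}\frac{2\pi}{r}\log|\TV_r(N)|=\Vol(N).
\]
\end{conj}
Among closed manifolds, the conjecture has been proved for surgeries on the figure-eight knot \cite{Oh,WY}, for families of surgeries on twist knots \cite{CZ}, and for long fillings of fundamental shadow links \cite{Sh,MWYY}.
For totally geodesic boundary, Y.~Meng, B.~Wu and Y.~Yang \cite{MWY} treated manifolds triangulated with one edge.
These proofs apply the saddle point method to an explicit potential function.

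The hypotheses in this paper are topological.
A \emph{reflection} is an isometric involution whose fixed point set is a non-empty surface.
\begin{thm}\label{thm:main}
Let $M$ be a closed oriented hyperbolic three-manifold that fibers over the circle and has a reflection $\iota$.
Then Conjecture~\ref{conj} holds for $M$ and for $N:=M/\iota$.
\end{thm}
Equivalently, the conjecture holds for every compact hyperbolic $N$ with non-empty totally geodesic boundary whose orientable double fibers, and for that double.
Each hypothesis is used in just one of the following two theorems.
Call a link \emph{even} if it is null-homologous modulo two, and put $v:=\Vol(M)/4\pi$.
\begin{thm}\label{thm:links}
Let $M$ be closed, oriented, hyperbolic and fibered.
Then $|Z_r(M)|\le e^{r(v+o(1))}$.
For every even link $L$ there are $C,c>0$ such that, for large $r$,
\[
|Z_r(M,L)|\le C|Z_r(M)|+e^{r(v-c)}.
\]
\end{thm}
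\begin{thm}\label{thm:lower}
Let $M$ be closed, oriented and hyperbolic, with a reflection.
Then there are finitely many even links $L_i$ with $\max_i|Z_r(M,L_i)|\ge e^{r(v-o(1))}$.
\end{thm}
\begin{cor}\label{cor}
The reflection group $W$ of a compact right-angled hyperbolic polyhedron has a torsion-free subgroup $W_0$ of finite index with the following property.
Conjecture~\ref{conj} holds for $\mathbb H^3/W_1$ whenever $W_1\subset W_0$ is normal and of finite index in $W$.
\end{cor}
\begin{rem}
We do not prove Conjecture~\ref{conj} for all fibered manifolds, nor for all manifolds with geodesic boundary.
Theorem~\ref{thm:links} reduces the closed fibered case to the conclusion of Theorem~\ref{thm:lower}, which we can prove only with a reflection.
\end{rem}
We compare the levels $r$ and $r+2$ by using both periods of the quantum dilogarithm.
This device comes from the study of quantum modularity \cite{GZ,Mu,Wh}.
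Our residue formula is a version of the quadratic relations of S.~Garoufalidis and D.~Zagier \cite{GZ}.
Its second factor is a variant of the state integral of T.~Liu, S.~Ming, X.~Sun, B.~Wu and T.~Yang \cite{LMSWY}, and we estimate it by their convexity method.
The rigidity argument uses the natural maps of G.~Besson, G.~Courtois and S.~Gallot \cite{BCG}.

Section~\ref{sec:pre} sets up the state sums, and Section~\ref{sec:sum} relates two consecutive levels.
In Section~\ref{sec:orbits} we bound twisted powers of the monodromy by volumes of orbits in the character variety.
Theorem~\ref{thm:lower} is proved in Section~\ref{sec:res}, and the other results in Section~\ref{sec:proof}.
The proofs of the lemmas are collected in Section~\ref{sec:lemmas}.

\section{Preliminaries}\label{sec:pre}
Put $e(x):=e^{2\pi ix}$, $\tau:=2/r$, $q:=e(\tau)$, $\{x\}:=2\sin\pi\tau x$, and $\{k\}!:=\{1\}\cdots\{k\}$.
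Colors are spins $a\in\frac12\Z$, with coordinates $y:=\tau(a+\frac12)$ and $X:=e(y)$.
Let $\cO$ be the ring of holomorphic germs at $\tau=0$.

Let $\Sigma$ be a closed surface of genus at least two.
Its TQFT space $V$ has dimension polynomial in $r$.
The skein algebra $\cS$ of $\Sigma$ over $\cO$ acts on $V$, and we let $\cA\subset\cS$ be the span of the even links.
At $\tau=0$, $\cS$ is the ring of functions on the $\mathrm{SL}(2;\C)$ character variety $\cX$, with signs fixed by a spin structure \cite{PS}.
The ring $\cA$ corresponds to $\cX/H^1(\Sigma;\Z/2)$.
The commutator divided by $\tau$ is a multiple of the Goldman bracket.

A \emph{chart} identifies $\Sigma$ with the boundary of a neighborhood of a trivalent ribbon graph.
The admissible colorings, half-integers included, form an orthogonal basis of a space $\mathbf V$; we scale them to have norm of modulus one.
The space $V$ consists of the vectors unchanged by adding cycles of color $(r-2)/2$.
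It has a basis indexed by the integer colorings.
The meridian $\gamma_e$ of an edge acts by $-X_e-X_e^{-1}$.

The \emph{wall forms} are $2y_e$ for an edge, and $\pm y_a\pm y_b\pm y_c$ for a vertex.
For such a form $\ell$ and $m\in\frac12\Z$, we call $e(\ell(y))-q^m$ an \emph{edge factor} or a \emph{face factor}, respectively.
A point $y$ is \emph{generic} if no wall form takes a value in $\frac12\Z$.

By the fusion rules, a link acts as a Laurent polynomial in the shifts $Y_e\colon a_e\mapsto a_e+1$ (half shifts allowed), with coefficients analytic in $(y,\tau)$ at generic points; see \cite{MP}.
Setting $\tau=0$ gives a Poisson, hence locally invertible, map $(y,Y)\mapsto\cX$.
By \cite{Go}, scaling $Y_e$ is the twist flow along $\gamma_e$.
Comparing degrees in $Y_e$ shows that $\log Y_e$ is, up to a universal sign, a Fenchel--Nielsen twist.

Any two charts are related by \emph{moves} of three kinds \cite{HT}:
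\begin{enumerate}
\item half or full twists along an edge, which are diagonal and Gaussian;
\item flips of an edge;
\item Dehn twists about the longitude $b$ of a loop edge.
\end{enumerate}
We realize the last by surgery on $b$, summing over all colors of $b$.
This also projects onto the vectors invariant under that loop.
By adding cancelling moves, we assume that each product of moves projects onto $V$ and replaces every edge.

A move of the second or third kind contributes one tetrahedral symbol.
Let $T_1,\dots,T_4$ be the color sums of its faces (the admissible triples) and $Q_1,Q_2,Q_3$ those of its quadrilaterals, and put $Q_4:=-2$.
Define
\begin{gather*}
t(z):=\frac{(-1)^z\{z+1\}!}{\prod_{i\le4}\{z-T_i\}!\prod_{j\le3}\{Q_j-z\}!},\qquad F:=\sum_zt(z),\\
R(z):=\frac{t(z+1)}{t(z)}=\frac{\prod_{j\le4}\{z-Q_j\}}{\prod_{i\le4}\{z+1-T_i\}},\\
\Delta(a,b,c):=(-1)^{a+b+c}\frac{\{a+b-c\}!\{a-b+c\}!\{b+c-a\}!}{\{a+b+c+1\}!}.
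\end{gather*}
Up to a factor of polynomial size, an entry of a product of moves is
\begin{equation}\label{eq:state}
\sum_{\text{internal colors}}(\text{Gaussians})\prod_{\text{edges}}(-1)^{2a}\{2a+1\}\prod_{\text{faces}}\Delta\prod_{\text{tetrahedra}}F.
\end{equation}
Here the \emph{external} edges and faces, those of the first and last charts, contribute the square roots of the moduli of their weights.
We use \eqref{eq:state} only when all external $y_e$ are near $y_0:=2/5$, where no further signs occur.

Let $B$ be the exterior of the planar tetrahedral graph, and $\beta\subset B$ a loop around two opposite edges.
Let $F_\beta$ be the evaluation with $\beta$ inserted, normalized like $F$, and put $\bF:=(F,F_\beta)^{T}$.
Over generic $X\in(\C^*)^6$ there are two characters $\sigma,\sigma^*$ of $\pi_1B$, distinguished by $\beta$.
Let $G$ be generated by the inversions $X_e\mapsto X_e^{-1}$ and by the sign changes of the $X_e$ that are even on every face.
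Inversions fix $\bF$.
A sign change multiplies $F_\beta$ by the signs of the two edges it encircles.

\begin{lem}\label{lem:tet}
For colors at more than a bounded distance from the walls:
\begin{enumerate}
\item $\bF(a+n)=C_n(X)\bF(a)$ for $n\in\Z^6$, where $C_n$ is rational over $\cO$ with only face and edge factors as denominators.
The entries of $\bF$ are independent over the meromorphic germs at $(y,\tau)=0$.
\item The cocycle $\widehat C_n:=C_n\prod_{\rm faces}(\Delta(a+n)/\Delta(a))^{1/2}$ is $G$-invariant up to sign.
\item Consider the five sums $\sum_zt(z)g(z)$ in which $g$ runs over a basis of the rational functions of $q^z$ that are bounded at $0,\infty$ and have the denominator of $R$.
Over the Laurent polynomials with $\tau$ and the face factors inverted, they span a shift-invariant module.
After inverting the edge factors, it has the basis $\bF$.
\item At $\tau=0$ the $C_n$ commute.
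Their two eigenlines correspond to $\sigma,\sigma^*$, and also to the two roots $q^z\in\C^*$ of $R=1$.
\end{enumerate}
\end{lem}
Let $Y_e(\sigma)$ be the eigenvalue of $\widehat C_e$ at $\sigma$.
In $t(z)\prod\Delta^{1/2}$, assign to each factor $\{k\}!^{\,\epsilon}$ the number $-\epsilon D(q^k)$, where $D$ is the Bloch--Wigner function.
Let $\nu(\sigma)$ be the sum of these numbers at $\tau=0$ and at the root belonging to $\sigma$.
Since $R=1$ there,
\begin{equation}\label{eq:dv}
d\nu=\sum_e\bigl(\log|Y_e|\,d\arg X_e-\log|X_e|\,d\arg Y_e\bigr).
\end{equation}

Extend the signed volume of a tetrahedron multilinearly to probability measures on $\overline{\mathbb H}{}^3$.
This is a bounded alternating cocycle.
Triangulate $B$ with its vertices on the six meridional annuli, and send each vertex to the uniform measure on the two fixed points of its meridian.
We call the total the volume of $\sigma$.
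\begin{lem}\label{lem:vol}
For one choice of orientation convention, $\nu(\sigma)$ is the volume of $\sigma$.
\end{lem}

\section{Summation}\label{sec:sum}
Put $\omega:=1+\tau$ and $\tau':=\tau/\omega=2/(r+2)$.
For a color $k$ and an integer $n$, let $y=\tau(k+\frac12)+n$.
Then $e(y)$ is the coordinate of $k$ at level $r$, and $e(y/\omega)$ is that of $k-n$ at level $r+2$.

Let $S$ be the double sine function, with $S(x+1)=2\sin(\pi x/\omega)S(x)$ and $S(x+\omega)=2\sin(\pi x)S(x)$.
Put $\Psi_1(x):=S(\omega+x)/S(\omega)$.
The two equations give
\begin{equation}\label{eq:fac}
\Psi_1(\tau k+n)=(-1)^{n(n+1)/2}\,\{k\}!_\tau\big/\{k-n\}!_{\tau'}.
\end{equation}
In $t(z)$ and in $\Delta$ these signs cancel against $(-1)^z$ and $(-1)^{a+b+c}$.
So $t_{\tau'}/t_\tau$ and $\Delta_{\tau'}/\Delta_\tau$ are values of meromorphic functions $\psi(y,w)$ and $\Psi_\Delta(y)$, where $w$ corresponds to $\tau z$.
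The sum $F$ behaves similarly.

\begin{lem}\label{lem:gauge}
There is a $2\times2$ matrix $\Psi_F(y)$, meromorphic on any strip $|\Im y|<T$ for small $\tau$, with the following properties.
\begin{enumerate}
\item $\Psi_F(\tau(k+\frac12)+n)\bF_\tau(k)=\bF_{\tau'}(k-n)$ for admissible $k$ and $k-n$, away from the hyperplanes in (2).
\item Its poles lie on hyperplanes $\ell(y)=m+\tau m'$, where $\ell$ is a wall form and $m,m'\in\frac12\Z$.
Both $|m'|$ and the order are $O(1+|m|)$.
On a strip, $\|\Psi_F\|\le(C/d)^{C(1+|y|)}$ with $d:=\min_\ell\{1,|\Im\ell(y)|\}$.
\item Near $y=0$, $\Psi_F\prod\Psi_\Delta^{1/2}$ is even in each $y_e$.
\item At $\tau=0$, $\Psi_F\prod\Psi_\Delta^{1/2}$ acts on the line of $\sigma$ by a scalar of modulus
$\exp\bigl(\nu(\sigma)/2\pi-\sum_e\Re y_e\log|Y_e(\sigma)|\bigr)$.
\end{enumerate}
\end{lem}

A \emph{twisted product} is a fixed sequence of moves and diagonal operators $\exp(rt_jf_j)$, where $t_j\in\C$ and $f_j$ is a polynomial in the meridians of the current chart.
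Let $K_r(a,t)$ be its entry at the external colors $a$.
Then $|K_r|\le e^{Cr(1+|t|)}$.
For a periodic row vector $p(y)$, let $K_r(a;p)$ be the state sum with $\prod F$ replaced by $p(y)\bigotimes\bF$.

Let $\Psi(y)$ be the product of the first rows of the $\Psi_F$, of the $\Psi_\Delta$, and of the remaining ratios between the two levels.
These ratios are
\[
\frac{\sin(2\pi y_e/\omega)}{\sin2\pi y_e},\qquad e(cy_e^2/\omega),\qquad \exp\bigl(t_j((r+2)f_j(y/\omega)-rf_j(y))\bigr),
\]
with real constants $c$ from the Gaussians.
By Lemma~\ref{lem:gauge}(3), $\Psi$ is even in each internal variable.

Let $E(y)$ be the product, over all wall forms, of even canonical products in $\ell(y)$.
We let them vanish at all $m+\tau m'$ with $|m'|\le C(1+|m|)$, to an order exceeding that of the poles of $\Psi$.
The counting function of these zeros is cubic.
Lemma~\ref{lem:gauge}(2) and the sub-mean-value inequality then give $|E|+|E\Psi|\le\exp(C(1+|y|)^{7/2})$ on strips.

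Let $h$ be an entire function of exponential type, even in each internal variable, and put $\chi:=E\,h\exp(-\sum y_e^4)$.
Summing over integer shifts of the internal variables, define
\[
g(y):=\sum_n\chi(\omega(y+n)),\qquad p(y):=\sum_n(\chi\Psi)(y+n).
\]
\begin{prop}\label{prop:level}
Let $n_0$ be a fixed integer shift of the external colors.
Then, up to a constant phase,
\[
K_{r+2}(a;g)=K_r(a+n_0;p),
\]
where $\chi$ and $\Psi$ are taken at the external value $\tau(a+n_0+\frac12)+n_0$.
\end{prop}
\begin{proof}
Both sides are sums over pairs $(k,l)$ of colorings with $k-l$ integral, weighted by $\chi(y)$ at $y=\omega(k+\frac12)-(l+\frac12)$.
The walls at level $r$ are $\ell(k+\frac12)\in r\Z$.

Suppose that $k$ and $l$ are on opposite sides of corresponding walls, or that one of them is within a bounded distance of a wall.
Then, for a suitable wall, $\ell(k+\frac12)=jr+u$ and $\ell(l+\frac12)=j(r+2)-u'$, with $|u|\le|u+u'|+C$.
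Hence $\ell(y)=u+u'+\tau u$, and both $\chi$ and $\chi\Psi$ vanish.

For any other pair with $\chi(y)\ne0$, either both colorings are inadmissible, or both are admissible.
In the second case Lemma~\ref{lem:gauge}(1) identifies the two terms.
\end{proof}

The functions $g$ and $p$ are even and periodic.
They are therefore functions of the meridians, and they insert links in $\Sigma\times I$.
Given $t$, an initial character has an \emph{orbit} through the twisted product.
A move changes only the marking, and $\exp(rt_jf_j)$ acts by the Hamiltonian flow of $f_j$, which is a twist along the meridians.

\begin{lem}\label{lem:push}
For bounded $t$ and external $y$ near $y_0$, inserting $g$, $p$, or a fixed link amounts to applying an operator in the external variables to $K_r$.
The error is $o(e^{-Cr})$ for every $C$.
The operator is a series in shifts of length $o(r)$, with smooth coefficients, converging uniformly with any exponential weight.
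Its limiting symbol is the value of the insertion on the orbit.
\end{lem}

Write $\eta:=\Im y$ and $G_j:=\Re(t_jf_j)$.
Let $\mathbf v$ be the sum of $\nu$ over the tetrahedra of an orbit.
By Lemma~\ref{lem:gauge}(4) and direct calculation of the other ratios, at $\tau=0$
\begin{equation}\label{eq:mod}
\log|\Psi(y)|=\frac{\mathbf v}{2\pi}+2\sum_j(G_j-\eta\cdot\nabla_\eta G_j)-\sum_e\Re y_e\log|\mathbf Y_e|.
\end{equation}
Here $\mathbf Y_e$ is the limiting ratio of consecutive summands in the direction $e$.
It is periodic in $y$.

\section{Twisted orbits}\label{sec:orbits}
Consider a twisted product that begins and ends with a string of operators $\exp(rs_i\gamma_i)$, where the $\gamma_i$ are simple closed curves generating $\cS$.
We fix these parameters $s$, and give each other parameter $t_j$ a weight $\Lambda_j\ge1$.
Put
\[
\Phi(y):=\lambda|y-y_0|^2,\quad W:=\Phi(y)+\sum_j\Lambda_j|t_j|^2,\quad \|K_r\|:=\sup_{a,t}|K_r(a,t)|e^{-rW}.
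\]
We take $\lambda$ so large that $|K_r|e^{-rW}\le e^{-r}$ unless $y$ is in a small ball about $y_0$ and $t$ is bounded.

\begin{prop}\label{prop:orbit}
For almost all small $s$, the quantity $\limsup r^{-1}\log\|K_r\|$ is at most $0$ or at most
\begin{equation}\label{eq:action}
\sup\Bigl(\frac{\mathbf v}{4\pi}+\sum_j\frac{|f_j|^2-\eta\cdot\nabla_\eta|f_j|^2}{4\Lambda_j}\Bigr)+O(|s|).
\end{equation}
The supremum is over the orbits of irreducible characters that satisfy $t_j=\overline{f_j}/2\Lambda_j$ and have all $y$ generic.
\end{prop}
\begin{proof}
Suppose that the upper limit exceeds $\kappa>0$.
For infinitely many $r$ we have $\|K_r\|\ge1$, and the functions $u_i:=e^{2i\kappa}K_{r-2i}/\|K_r\|$, $i\ge0$, have norm at most one at their own levels.
Along an ultrafilter, $u=(u_i)$ is a unit vector in the Banach space of bounded sequences in the ultraproduct.

Multiplication by $y$ and $t$, the external shifts $Y^n$, and $(\mathsf Eu)_i:=u_{i+1}$ commute in the limit.
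They are bounded on the closed subspace that they generate from $u$.
So they have a joint approximate eigenvalue there \cite{SZ}, which we denote by the same letters.

The operator $e^{-2n\cdot\nabla\Phi}Y^n$ is an isometry, and $e^{2(W-y\cdot\nabla\Phi)}\mathsf E$ is a contraction.
Hence $y$ is real, and
\begin{equation}\label{eq:eig}
\log|Y|=2\nabla\Phi(y),\qquad|\mathsf E|\le e^{-2(W-y\cdot\nabla\Phi)}.
\end{equation}
Thus the initial and final characters lie on maximal totally real manifolds $\mathcal L_0$ and $\mathcal L_1$.
By Lemma~\ref{lem:push}, they are the ends of one orbit.

Inserting $f_j$ is the operator $r^{-1}\partial/\partial t_j$.
At a point where the weighted modulus of an approximate eigenvector is maximal, its logarithmic derivative in $t_j$ is $2r\Lambda_j\bar t_j$.
So $f_j=2\Lambda_j\bar t_j$ on the orbit.

We next show that the orbit is generic for almost all $s$.
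With $t_j=\overline{f_j}/2\Lambda_j$, each step is a real-analytic diffeomorphism of the irreducible characters.
Each of the two end strings is a submersion in its own parameters.
So the orbits from $\mathcal L_0$ to $\mathcal L_1$, with $s$ varying, form a manifold of the same dimension as the space of $s$.
It submerses onto the space of initial points and initial parameters, and likewise at the final end.
No open part of $\mathcal L_0$ or $\mathcal L_1$ lies in a complex hypersurface.
Hence the non-generic orbits form a null set, and so does its projection to $s$.

Now apply Proposition~\ref{prop:level}.
It gives $g=e^{-2\kappa}\mathsf E\,Y^{n_0}p$ on the orbit, for every $h$ and $n_0$.
Since $y$ is generic, $E(y+n)\ne0$ for all $n$.
We can choose $h$ to vanish at all but any one of the points $y+n$.
Therefore $\mathsf E\ne0$, and
\[
|\Psi(y+n)|\,|Y^{n_0}|=e^{2\kappa}/|\mathsf E|
\]
for every $n$, where $n_0$ is the external part of $n$.
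By \eqref{eq:mod}, $|\mathbf Y_e|=1$ on internal edges and $|\mathbf Y_e|=|Y_e|$ on external ones.
With \eqref{eq:eig} we obtain
\[
\kappa\le\frac{\mathbf v}{4\pi}+\sum_j(G_j-\eta\cdot\nabla_\eta G_j)-W.
\]
The end strings contribute $O(|s|)$ to the sum, since their characters stay in a compact set.
Substituting $t_j=\overline{f_j}/2\Lambda_j$ gives \eqref{eq:action}.
\end{proof}

Let $M$ be the mapping torus of a pseudo-Anosov class $\varphi$, which acts on $V$ by $U$.
For an irreducible $\rho$, take as base point the minimizer of the sum of the hyperbolic cosines of the displacements of fixed generators.
This gives a straight surface depending smoothly on $\rho$.
Let $c(\rho)$ be the volume of the straight chain between the surfaces of $\rho$ and $\varphi\rho$.
It is bounded and continuous.

We work modulo $H^1(\Sigma;\Z/2)$.
The hyperbolic structure gives a smooth fixed point $\rho_\varphi$ with $c(\rho_\varphi)=\Vol(M)$.
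By M.~Kapovich \cite{Ka}, $d\varphi$ has no eigenvalue of modulus one at $\rho_\varphi$.

\begin{lem}\label{lem:rigid}
Put $c_n(\rho):=\sum_{i<n}(c(\varphi^i\rho)-\Vol(M))$.
There is a constant $C$ such that every neighborhood $\cU$ of $\rho_\varphi$ has the following properties.
\begin{enumerate}
\item For some $\kappa>0$, $c_n(\rho)\le C-\kappa\,\#\{i<n\mid\varphi^i\rho\notin\cU\}$.
\item For some $\kappa_0>0$, $c_n(\rho)\le-2\kappa_0$ whenever $\rho$ and $\varphi^n\rho$ are close enough to $\rho_\varphi$ and the orbit between them leaves $\cU$.
\end{enumerate}
\end{lem}

Puncture $\Sigma$, and filter skeins by their intersection number with an ideal triangulation.
The even multicurves form a finitely generated monoid, whose addition gives the leading term of the product \cite{AF}.
Let $z_1,\dots,z_p$ be its generators, each minus its value at $\rho_\varphi$.
Then the ordered monomials $z^\alpha$ span $\cA$.
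Moreover $[z_i,z_k]/\tau$ is a combination of such monomials, of filtration at most that of $z_iz_k$.

\begin{prop}\label{prop:gauss}
There are $j$, $C$ and $\epsilon>0$ with the following property.
For each fixed $n$ and all large $r$, any words $w_1,\dots,w_n$ in the $z_i$, of lengths $m_i\le\epsilon r$, satisfy
\[
\|U^jw_1\cdots U^jw_n\|\le e^{r(njv+C)}\prod_i(Cm_i/r)^{m_i/2}.
\]
\end{prop}
\begin{proof}
\emph{The twisted product.}
After each $U^j$ we put a \emph{station}.
It visits, for each $i$, a chart in which $z_i$ is diagonal.
There it twists by $z_i$ and by $(\gamma^2-\gamma(\rho_\varphi)^2)^k$, for each component $\gamma$ of the multicurve.
All these parameters have weight $\Lambda$.
For large fixed $k$, the sum of their terms in \eqref{eq:action} is bounded above, because $-\eta\,\partial_\eta|\gamma|^{4k}$ dominates as $|\gamma|\to\infty$.
Next to the end strings we also twist, with weight one, by a fixed list of simple closed curves chosen below.

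For a pants decomposition $P$, send vertices on its curves to their fixed point measures.
Let $f_P(\rho)$ be the volume of the prism from the straight surface of $\rho$ to this ideal surface.
Each simplex of the prism has a finite vertex.
So $f_P$ is bounded, and continuous in $\rho$ and the fixed points.
By Lemma~\ref{lem:vol}, a move from $P$ to $P'$ contributes $f_{P'}-f_P$ to $\mathbf v$.
(The solid torus of a surgery has all its vertices at one measure.)

Hence $4\pi$ times the expression in \eqref{eq:action} equals $\sum c(\rho_i)$, plus one term for each station, plus a quantity bounded above independently of $n$.
Here $\rho_0,\dots,\rho_{nj}$ is the orbit.
The station terms are bounded above uniformly.
They are $O(\operatorname{dist}(\rho,\rho_\varphi))$ near $\rho_\varphi$, and tend to zero on compact sets as $\Lambda\to\infty$.
The station map fixes $\rho_\varphi$ and tends to the identity in $C^1_{\rm loc}$.

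\emph{The bound for orbits.}
Subtract $\Vol(M)$ from each $c(\rho_i)$.
By hyperbolicity, there is a neighborhood $\cU$ in which the distances to $\rho_\varphi$ along an orbit segment sum to at most a constant times those of its ends.
This holds for all large $\Lambda$.
Take $\kappa_0$ for $\cU$ from Lemma~\ref{lem:rigid}(2), and mark the times at which the orbit is $\delta$-close to $\rho_\varphi$.
Call a segment between consecutive marks an \emph{excursion} if it leaves $\cU$.

A run between two excursions contributes $O(\delta)$, which is less than $\kappa_0$ for small $\delta$.
Apply Lemma~\ref{lem:rigid}(1) to the $\delta$-neighborhood between successive stations.
An excursion of length $l$ then contributes at most $C(l/j+2)-\kappa(l-1)$.
Fix $j>2C/\kappa$.
Excursions longer than some $l_0$ contribute at most $-\kappa_0$.
Shorter ones stay in a compact set and converge to true orbit segments as $\Lambda\to\infty$.
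So they too contribute at most $-\kappa_0$, once $\Lambda$ is large.
The two unfinished segments at the ends contribute at most a constant.

Thus \eqref{eq:action} is at most $njv+C+O(|s|)$.
The function $r^{-1}\log\|K_r\|$ is plurisubharmonic in $s$ and uniformly bounded above.
By Fatou's lemma, the bound $njv+C$ also holds at $s=0$.

\emph{From one entry to the norm.}
The integer colorings form a finitely generated monoid, whose generators are carried by multicurves on $\Sigma$.
A product of their powers takes the vacuum to any prescribed coloring plus lower ones.
The projector onto one coloring is a polynomial in the meridians of degree $O(r)$, with coefficients $e^{O(r)}$, by Lagrange interpolation.
The transposed construction takes a coloring near $y_0$ to the vacuum.

Let the list of curves at the ends consist of all these curves.
Cauchy's formula in their parameters then bounds every entry on $V$ by $e^{Cr}\|K_r\|e^{r\Lambda|t|^2}$.
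Cauchy's formula in the station parameters gives the assertion for ordered monomials, because
\[
\min_{x>0}\,m!\,(rx)^{-m}e^{r\Lambda x^2}\le(Cm/r)^{m/2}.
\]

\emph{Reordering.}
When a word of length $m$ is put in order, the filtration keeps all lengths at most $l:=Cm$.
Give a word the weight $\varrho^{\rm length}e^{{\rm inversions}/l}$, where $\varrho^2:=C'l/r$.
Undoing one inversion multiplies the total weight by at most $e^{-1/l}+C\tau/\varrho^2$, which is less than one for large $C'$.
So the word equals $\sum c_\alpha z^\alpha$, with $|\alpha|\le l$ and $\sum|c_\alpha|\varrho^{|\alpha|}\le(e\varrho)^m$.
This gives the assertion for all words.
\end{proof}

\section{A residue formula}\label{sec:res}
In this section we prove Theorem~\ref{thm:lower}.
Put $N:=M/\iota$.

Subdivide the Kojima decomposition of $N$ and insert flat tetrahedra.
By \cite[\S4]{ZQY}, its dihedral angles are a limit of angle structures by hyperideal tetrahedra; the construction does not use orientability.
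We increase the angles slightly.
For any $\epsilon>0$ we get hyperideal tetrahedra of total volume greater than $\Vol(N)-\epsilon$, with angle sum $\Theta_e>2\pi$ at every edge.

Let $n$ be the number of edges.
For $\varepsilon\in\{\emptyset,\beta\}^{\rm tetrahedra}$, let $F_\varepsilon(a)$ be $\prod\Delta$ times the corresponding product of $F$'s and $F_\beta$'s, extended by zero to inadmissible $a$.
By the chain-mail description \cite{BP}, for a monomial $P$ the sum
\begin{equation}\label{eq:TV}
\sum_{a\in\Z^n}P(\gamma)\prod_e(X_e-X_e^{-1})\,F_\varepsilon(a)
\end{equation}
equals $Z_r(M,L)$ for a fixed link $L$, up to a factor of polynomial size.
We now let $G$ act on the $n$ global variables.
Its sign changes form $H^1(N,\partial N;\Z/2)$, and the loop $\gamma_e$ is the double of the edge $e$.
So $L$ is even if $P(\gamma)F_\varepsilon$ is $G$-invariant.

\emph{Two modules.}
Let $\mathbb K$ be the fraction field of $\cO$, and let $\cR$ be $\mathbb K[X^{\pm1}]$ with the face factors inverted.
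Let $\Gamma:=2\Z^n$ act by shifts.
The ring $\cR$ has no non-trivial $\Gamma$-invariant ideal.
By Fitting ideals, a finitely generated $\cR$-module with a $\Gamma$-action is projective.
Two such lattices in the same generic fiber coincide.

Let $\cN$ be the tensor product of the modules in Lemma~\ref{lem:tet}(3), twisted by $\prod\Delta$.
The signs in Lemma~\ref{lem:tet}(2) are trivial on $\Gamma$.
So $G$ acts on $\cN$ and normalizes $\Gamma$, and the shifts of the $F_\varepsilon$ generate $\cN$.

Let $\cN_1$ be the module over $\mathbb K[X^{\pm1}]\rtimes\Gamma$ with generators $F_\varepsilon$, subject to those relations of $\cN$ whose $G$-images hold at \emph{every} $a\in\Z^n$ for large $r$.
Any relation of $\cN$ has this property after multiplication by face factors.
Hence $\cR\otimes\cN_1=\cN$.

\emph{A dual solution.}
Let $x!_\tau$ be the interpolation of $\{k\}!$ at $x=\tau k$ by the double sine function with periods $1$ and $\tau$.
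For $\Re x$ in a compact subset of $(0,1)$,
\[
\log|x!_\tau|=-\frac r{2\pi}\phi(x)+O(\log r+|\Im x|),\qquad\phi(x):=-\pi\Re\int_{1/2}^x\log(2\sin\pi u)\,du.
\]
The function $\phi$ vanishes on $\Re x=\frac12$, and is convex in $\Im x$ for $\Re x<\frac12$.

We have $\{k\}!\{r-1-k\}!=\pm(-1)^kr$.
So, taking $Q_4=r-2$ now, $1/t(z)$ is $\pm r^{-1}$ times the product of the eight factorials $\{z-T_i\}!$ and $\{Q_j-z\}!$.
Let $t^\vee(y,w)$ be its interpolation.
It is holomorphic for $\Re y$ near $\frac12$ and $\frac32<\Re w<2$, and decays exponentially in $\Im w$.
Likewise $1/\Delta$ is interpolated by four factorials, whose arguments have real part near $\frac12$.

Write $R(w)$ for $R$ at $q^z=e(w)$.
For each tetrahedron put
\[
H(y):=\frac1{2i}\int_{\Re w=\rm const}t^\vee(y,w)\Bigl[\sum_zt(z)\Bigl(\frac{R(z)}{R(w)}-1\Bigr)\cot\pi(w-\tau z)\Bigr]dw,
\]
where the bracket is read as an element of the module of Lemma~\ref{lem:tet}(3).
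At a lattice point $y$, shifting $z$ and $w$ in the first term leaves an integral around a strip of width $\tau$.
It has one residue, so $H$ evaluates to $t\,t^\vee=1$.

The element $H$ is invariant under shifts of the colors.
Indeed, a shift multiplies the cotangent by $g(z)/g(w)$, where $g$ is the ratio of the two summands.
The function $(g(z)/g(w)-1)\cot\pi(w-\tau z)$ is a finite sum of products of a function of $z$ and a function of $w$ that is regular near the contour.
Such products contribute zero.

Multiply the $H$'s, the interpolations of the $1/\Delta$, and $\prod_e\cos^2\pi(y_e/\tau-\frac12)$.
We get a $\Gamma$-invariant holomorphic section $\mathbf H(y)$ of $\cN$ near $\Re y=\frac12$.
It evaluates to $1$ at lattice points.
It vanishes when some $1-y_e$ is a lattice value, since $r$ is odd.

Write $\Im y=l/2\pi$.
If $l$ is the vector of edge lengths of a hyperideal tetrahedron, the sum of the eight $\phi$'s has a critical point with $\frac32<\Re w<2$.
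The critical value is the volume plus $\frac12\sum\theta_el_e$, and its gradient in $l$ is $\theta/2$; see \cite{MU} and \cite[\S3.1]{LMSWY}.
This value continues through $l=0$ as an even function of each $l_e$.

For each pattern of signs of $l$, take the contours through the critical points belonging to our tetrahedra.
Convexity gives, for fixed $\mu\in\cN^\vee$ and $\Re y=\frac12+O(\tau)$,
\begin{equation}\label{eq:decay}
|\mu(\mathbf H)|\le r^Ce^{C|l|}\exp\Bigl(-\frac r{2\pi}\Bigl(\Vol(N)-\epsilon+\sum_e\frac{(\Theta_e-2\pi)|l_e|}2\Bigr)\Bigr).
\end{equation}
The term $-2\pi$ comes from the cosines.

\emph{The residue formula.}
Fix $y^0=\frac12+O(\tau)$ off all the lattices that occur.
For $g\in G$, define a functional on $\cP_0:=\cN_1\otimes_{\mathbb K}\cN^\vee$ by
\[
I^g(u\otimes\mu):=\sum_a(gu)(a)\int_{\Re y=y^0}\mu(\mathbf H(y))\,dy.
\]
Let $X$ and $\widetilde X$ be the variables of the two factors, and put $D_j:=\widetilde X_j/X_j-1$.
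These form a regular sequence, because $\cN^\vee$ is flat.
Put $\cP_j:=\cP_{j-1}[D_j^{-1}]/\cP_{j-1}$.
Since $\cP_0/(D)=\operatorname{End}_{\cR}\cN$, the element $b_n:={\rm id}/\prod D_j\in\cP_n$ is invariant under the diagonal action of $\Gamma$.

Let $\mathsf s_1,\dots,\mathsf s_n$ generate $\Gamma$, and apply the connecting homomorphisms in the cohomology of $\Gamma$.
The Koszul complex gives elements $b_j\in\cP_j$, with lifts $\tilde b_j$, such that
\[
(\mathsf s_j-1)\tilde b_j\equiv b_{j-1}\mod\sum_{i>j}(\mathsf s_i-1)\cP_{j-1}[D_j^{-1}].
\]
The elements $b_j$ do not depend on $r$ or on $\epsilon$.

Define $I^g_j$ on $\cP_j$ by replacing the first $j$ integrals with $2\pi i$ times the sums of residues in $y^0<\Re y_i<y^0+2\tau$.
Then $I^g_{j-1}$ extends to $\cP_{j-1}[D_j^{-1}]$, and is invariant under $\mathsf s_i$ for $i>j$.
Moving the $j$th contour gives $I^g_{j-1}(b_{j-1})=\pm I^g_j(b_j)$.
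Therefore $I^g(b_0)$ is, up to an overall sign, the sum of the values of ${\rm id}$ at the points with $e(y)=gX(a)$ and $y$ in that box.

For $g=1$ this sum is $2^n$.
If $g\ne1$ is a product of inversions, $\mathbf H$ vanishes at these points.
If $g$ changes some sign, then $X_e(a)$ is near $1$ on two sides of some face and near $-1$ on the third.
Such an $a$ is far from admissible.
Hence $I^g(b_0)=0$ for all $g\ne1$.

Project the first factor of $b_0$ onto the character of $G$ by which $\prod(X_e-X_e^{-1})$ transforms.
We obtain an identity
\[
\pm\frac{2^n}{|G|}=\sum_ic_i(\tau)\,\Sigma_i\int\mu_i(\mathbf H)\,dy.
\]
Here $c_i\in\mathbb K$, and the $\Sigma_i$ are finitely many sums \eqref{eq:TV} that belong to even links.
Since $\Vol(M)=2\Vol(N)$, the estimate \eqref{eq:decay} proves Theorem~\ref{thm:lower}.\qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}
\begin{proof}[Proof of Theorem~\ref{thm:links}]
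Let $\mathfrak m\subset\cA$ be the ideal generated by $\tau$ and the $z_i$.
Let $\mathbf M$ be a fixed matrix over $\cA$.
Let $\mathbf f$ be a product of $m$ matrices from a fixed finite set of matrices over $\mathfrak m$.
The ideal $\mathfrak m$ is $\varphi$-invariant.
So $(\mathbf MU\mathbf f)^j$ is $U^j$ times a product of $jm$ such matrices and $j$ other fixed matrices.

Expand this into words, apply Proposition~\ref{prop:gauss} to its $n$th power, and take $n$ large.
Uniformly for $m\le\epsilon'r$, we get
\begin{equation}\label{eq:rad}
\text{spectral radius of }\mathbf MU\mathbf f\ \le\ e^{r(v+o(1))}(Cm/r)^{m/2}.
\end{equation}
Let $b_m$ be the maximum of $|\tr(Uw)|$ over the words $w$ of length $m$.
It satisfies the same bound, since $\dim V$ is polynomial.
As $b_0=|Z_r(M)|$, this proves the first assertion.

Next we compare $b_m$ with $b_0$.
Cyclicity of the trace gives
\[
\tr\bigl(Uw(z_i-\varphi^{-1}z_i)\bigr)=\tr\bigl(U[\varphi^{-1}z_i,w]\bigr).
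\]
The number $1$ is not an eigenvalue of $d\varphi$.
So each $z_k$ is a linear combination of the $z_i-\varphi^{-1}z_i$, modulo $\tau$ and words of length at least two.
Hence
\[
b_{m+1}\le C\tau(m+1)\max_{-1\le i\le C}b_{m+i}+C\max_{2\le i\le C}b_{m+i}.
\]
Take $m_0:=\lfloor\epsilon''r\rfloor$ and $\varrho^2:=C'\epsilon''$, with $C'$ large and then $\epsilon''$ small.
The inequality shows that a non-zero maximum of $b_m\varrho^{-m}$ over $m\le m_0+C$ is not attained in $1\le m\le m_0$.
For $m_0<m\le m_0+C$ we use \eqref{eq:rad}.
Thus, for some $c>0$,
\begin{equation}\label{eq:bm}
b_m\le\varrho^m\bigl(b_0+e^{r(v-c)}\bigr)\qquad(m\le m_0).
\end{equation}

Finally let $L$ meet the fiber in $2k$ points.
Then $Z_r(M,L)$ is, up to a phase, the trace of an operator $\Omega$ on the space $V'$ of the marked surface.
A \emph{cup} is a tangle from $\emptyset$ to these points, and a \emph{cap} goes the other way.
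We use only cups and caps in one relative homology class modulo two.
Changing that class by $x$ changes the class of ${\rm cap}\circ\Omega\circ{\rm cup}$ by $(\varphi-1)x$.
Since $L$ is even, we can choose the class so that $\Omega$ preserves it.

By the monoid argument of Section~\ref{sec:orbits}, these cups form a finitely generated right $\cA$-module.
Their images span $V'$.
Indeed, the cups of all classes do, and simple closed curves act invertibly because $r$ is odd.

At $\tau=0$, tangles are equivariant functions on representations \cite{PS}.
Since $\rho_\varphi$ is Zariski dense, the cups span $(\C^2)^{\otimes2k}$ there.
So
\[
1=\sum_i{\rm cup}_i\,{\rm cap}_i+\mathsf D,
\]
where $\mathsf D$ vanishes modulo $\mathfrak m$.

On generators of the module of cups, $\Omega$ acts as $\mathbf MU$ and $\mathsf D$ as a matrix $\mathbf D$ over $\mathfrak m$.
Thus $\Omega\mathsf D^m$ is a quotient of $\mathbf MU\mathbf D^m$.
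If $m$ is a small multiple of $m_0$, then \eqref{eq:rad} gives $|\tr(\Omega\mathsf D^m)|\le e^{r(v-c')}$.
On the other hand,
\[
\tr\bigl(\Omega(1-\mathsf D^m)\bigr)=\sum_{l<m}\sum_i\tr({\rm cap}_i\,\Omega\mathsf D^l\,{\rm cup}_i).
\]
By \eqref{eq:bm}, the $l$th term is at most $C(C\varrho)^l(b_0+e^{r(v-c)})$.
Summing over $l$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor}]
Theorems~\ref{thm:links} and~\ref{thm:lower} give $|Z_r(M)|=e^{r(v+o(1))}$.
Since $M=DN$, this is the conjecture for both $M$ and $N$.

For the corollary, choose $W_0\subset[W,W]$ so that $\mathbb H^3/W_0$ fibers \cite{Ag}.
A generating reflection $s$ acts on $\mathbb H^3/W_1$.
Abelianizing shows that every element of finite order in $sW_1$ is conjugate to $s$.
So the fixed point set is a surface.
\end{proof}

\section{Lemmas}\label{sec:lemmas}
\begin{proof}[Proof of Lemma~\ref{lem:tet}]
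Four discs cut $B$ into two balls.
Filter the skein module of $B$ by intersections with them; the steps are finitely generated direct summands.
At $\tau=0$ we get the $\mathrm{SO}(4)$-invariants of four vectors in $M_2(\C)$, restricted to $\mathrm{SL}(2;\C)^4$.
These are generated by six inner products and a determinant.
The square of the determinant is the Gram determinant, which is not a square in the $X_e$.
By Nakayama's lemma, $\emptyset$ and $\beta$ generate the skein module over $\cO[\gamma_1,\dots,\gamma_6]$.

Consider a boundary curve that meets $\gamma_e$ twice and no other meridian.
It acts on $\bF\prod\Delta^{1/2}$ by the $q$-Racah three-term operator in $a=a_e$.
Its outer coefficients are $u(a+1)/\{2a+1\}\{2a+2\}$ and $u(a)/\{2a\}\{2a+1\}$, where
\[
u(a)^2=\prod_{\text{two faces}}\{a+b+c+1\}\{a+b-c\}\{a-b+c\}\{b+c+1-a\}.
\]
The operator $[\gamma_e,\cdot\,]/\tau$ preserves skeins.
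Lagrange interpolation in it isolates either outer term, with edge factors as denominators.
This gives the matrices $C_n$.
The inversion of $X_e$ exchanges the two outer terms, and the other generators of $G$ preserve $u^2$.
This proves (2).

A relation between $F(a)$ and $F(a+e)$ over meromorphic germs would, in its lowest homogeneous part, make the ratio of consecutive classical $6j$-symbols rational.
That is impossible, since consecutive Racah polynomials are coprime and have unbounded degree.
This proves (1).

For (3), let $\mathsf N(z)$ and $\mathsf T(z+1)$ be the numerator and denominator of $R$.
A shift multiplies $t$ by a bounded rational function of $q^z$, with poles among the zeros of $\mathsf T(z+i)$ and $\mathsf N(z-i)$, $i\ge1$.
The resultants of shifts of $\mathsf N$ and $\mathsf T$ are products of face factors.
So the relations
\[
\sum_zt(z)\bigl(R(z)h(z+1)-h(z)\bigr)=0
\]
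reduce every such sum to the five.
Since $R\to q^{\mp1}$ as $q^{\pm z}\to\infty$, the choices $h=1,q^{\pm z}$ give three relations among the five.
Their span therefore has rank two, and agrees generically with that of $\bF$.
Shift-invariant lattices are unique, by the Fitting ideal argument of Section~\ref{sec:res}.
This proves (3).

At $\tau=0$ and generic $X$, the three relations remain independent.
The quotient is the algebra of functions on the two roots of $R=1$.
The skein lattice reduces to the quadratic field of $\sigma,\sigma^*$, and is generated by the shifts of $F$, because $\beta$ is a boundary curve.
So this field maps to that algebra, sending $1$ to $1$ and commuting with shifts.
The map is an isomorphism, which proves (4).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:vol}]
Glue $\sigma$ to $\sigma^*$ along the four pairs of pants.
This gives a representation of a link complement.
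Its peripheral eigenvalues are $X_e$ and $(Y_e(\sigma)/Y_e(\sigma^*))^{1/2}$, up to sign and a universal inversion.
By \eqref{eq:dv} and Hodgson's variation formula \cite[\S4.5]{CCGLS}, its volume has the same differential as $\nu(\sigma)-\nu(\sigma^*)$, up to a universal sign.
Both are odd under the exchange of the two sheets of a connected double cover, so they agree.

The mirror symmetry of $B$ exchanges $\sigma$ and $\sigma^*$, so their volumes are opposite.
The planar curve in the preceding proof is the meridian of the opposite edge.
Its three-term relation gives $Y_e(\sigma)Y_e(\sigma^*)=\pm1$.
By \eqref{eq:dv}, $\nu(\sigma)+\nu(\sigma^*)$ is constant.
At $X=(-1,\dots,-1)$ the two values are $\pm8D(i)$, so the constant is zero.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:gauge}]
We have $\psi(y,w+\omega)=\psi(y,w)/R(w)$.
The quadratic exponents of the eight double sines cancel, so $\psi=O(e^{C|\tau w|})$ on vertical lines.
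Put $k(z,w):=\cot\pi(w-\tau z)-\cot\pi w$.
For fixed colors and small $\tau$, integration around the strip $|\Re w|<\omega/2$ gives
\begin{equation}\label{eq:MB}
F_{\tau'}=\psi(y,0)F_\tau+\frac1{2i}\int\psi(y,w)\sum_zt(z)\Bigl(\frac{R(z)}{R(w)}k(z+1,w+\omega)-k(z,w)\Bigr)dw.
\end{equation}
The inner sum is a combination of the five sums.
As $\Im w\to\pm\infty$, it tends exponentially fast to a multiple of $\sum t(R-1)=0$.
So \eqref{eq:MB} defines the first row of $\Psi_F$ near $(y,\tau)=0$.

The poles of the integrand lie on affine hyperplanes, so taking residues continues this row to any bounded region.
Since $F_\beta$ is a combination of shifts of $F$, we also get the second row.
By independence,
\begin{equation}\label{eq:shift}
\Psi_F(y+\tau n)\,C_n(e(y);\tau)=C_n(e(y/\omega);\tau')\,\Psi_F(y).
\end{equation}

At $\tau=0$, the same contour integral shows that $\Psi_F$ acts on the line of a root $w$ of $R=1$ by $\psi(y,w)$.
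Moreover $d\log\Psi_1=\pi x\cot\pi x\,dx$ at $\tau=0$, so
\[
\log|\Psi_1(x)|=D(e(x))/2\pi+\Re x\,\log|2\sin\pi x|.
\]
This proves (4).

A meromorphic solution of \eqref{eq:shift} is unique up to a function of $\tau$.
Indeed, the trace and determinant of the quotient of two solutions are invariant under $\tau$-shifts, hence independent of $y$.
The leading coefficient of its traceless part commutes with the $C_n$ at $\tau=0$.
So it is a meromorphic multiple of the square root of the Gram determinant, and has constant square.
It must vanish.

By Lemma~\ref{lem:tet}(2), reflecting $y_e$ therefore multiplies $\Psi_F\prod\Psi_\Delta^{1/2}$ by $\pm1$.
The eigenvalues at $\tau=0$ are continuous and non-zero at a general point of $y_e=0$.
So the sign is $+$, which proves (3).

Uniqueness also gives $\Psi_F(y+e)=c(\tau)\,C_{-e}(e(y/\omega);\tau')\Psi_F(y)$ for each unit vector $e$.
Evenness forces $c^4=1$, and \eqref{eq:fac} gives $c(0)=1$.
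So $c=1$.
This extends $\Psi_F$ to strips.
It also gives (1), first for small $\tau$ and then by continuation in $\tau$.

A polar divisor other than a wall would propagate under $\Z^6+\tau\Z^6$, which is dense for irrational $\tau$.
So a bounded region meets only finitely many polar hyperplanes, all of them walls.
A point $y$ is reached from that region in $O(1+|y|)$ unit steps.
This gives (2).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:push}]
Call a family of elements of $\cS$ \emph{tame} if:
\begin{itemize}
\item it is given by non-commutative polynomials of degree $o(r)$ in fixed generators;
\item $\sum|\text{coefficient}|\,T^{\text{length}}$ stays bounded for every $T$;
\item its operator norm is $e^{O(r)}$.
\end{itemize}
Near $y_0$, a word of length $m=o(r)$ is a difference operator of weighted norm at most $C^m$.
So it is enough to move each insertion to the initial end as a tame family.
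Products, and conjugation by moves, preserve tameness.

Let $x$ be a fixed link, $\gamma$ a meridian, and $\delta:=[\gamma,\cdot\,]/\tau$.
The link $x$ changes colors by a bounded amount.
So it is killed by
\[
\prod_{|n|\le n_0}\Bigl(\delta-\frac{\gamma(y)-\gamma(y+\tau n)}{\tau}\Bigr),\qquad n\in\tfrac12\Z.
\]
This product is even in $y$, so it is a monic polynomial in $\delta$ over $\cO[\gamma]$.
Hence $x$ lies in a finitely generated module over the polynomials in the meridians, which is stable under $r[f,\cdot\,]$.
It follows that $e^{rtf}xe^{-rtf}$ is an entire series in the generators.
Its coefficient of $t^k$ has degree $O(k+1)$, and its limit at $\tau=0$ is the Hamiltonian flow.

Substitute these series in a tame family of degree $m$.
The family changes colors by $O(m)$, so its conjugate has norm at most $e^{Cr+C|t|m}$.
By Cauchy's estimate, truncation at order $m'$ in $t$ makes an error $e^{Cr}(Cm/m')^{m'}$.
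We can choose $m'=o(r)$ so that this is $o(e^{-Cr})$ for every $C$.
Thus twisting preserves tameness up to the allowed error.

Finally, $g$ and $p$ are bounded on every strip for large $r$.
So their Fourier series can be truncated at degree $o(r)$, and polynomials in meridians of charts give tame families.
The meridian of a surgery curve $b$ becomes a longitude of $b$, and the change of framing multiplies Chebyshev polynomials by numbers of modulus one.
This cable of $b$ may link the fixed loop $\beta$.
Only boundedly many strands separate it from a copy of $b$ above $\beta$.
So, as above, it satisfies a monic equation over that copy, and the insertion is again tame.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rigid}]
By continuity we may assume that $\rho$ is Zariski dense.
The group $\pi_1\Sigma\subset\pi_1M$ acts amenably on $S^2=\partial\mathbb H^3$.
So there is a $\rho$-equivariant measurable map $\xi\colon S^2\to\operatorname{Prob}(S^2)$ \cite{Zi}.
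Let $\mu_x$ be the average of $\xi$ against the visual measure from $x$.

The action on $S^2\times S^2$ is ergodic \cite{Re}, so $\sum_p\mu_x(\{p\})^2$ is constant in $x$.
Each $\mu_x(\{p\})$ is harmonic, hence constant.
The heaviest atoms would then form a finite invariant set.
So $\mu_x$ has no atoms, and it has a barycenter $\mathsf F(x)$.

Let $\theta$ and $\zeta$ be the unit vectors at $x$ and $\mathsf F(x)$ that point to a random boundary point and to its random image.
Put $H:=\mathbb E[\zeta\otimes\zeta]$.
Then $(1-H)\,d\mathsf F=2\,\mathbb E[\zeta\otimes\theta]$.
By the Cauchy--Schwarz inequality and \cite[Appendix~B]{BCG}, $\operatorname{Jac}\mathsf F\le1$.
If $\operatorname{Jac}\mathsf F(x)\to1$, then $H\to\frac13$ and $3\,\mathbb E[\zeta\otimes\theta]$ approaches $\mathrm{SO}(3)$.
After conjugating $\rho$, we then have $\mathbb E|\zeta-\theta|^2\to0$.
So $\mathsf F$ tends to the identity in $C^1_{\rm loc}$.
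By equivariance, $\rho$ tends to the geometric holonomy in the marking of the level of $x$.

Cut $\mathbb H^3/\pi_1\Sigma$ into fundamental slabs.
Let $d_i\ge0$ be the integral of $1-\operatorname{Jac}\mathsf F$ over the $i$th slab.
Stokes' theorem gives
\[
c_n(\rho)=-\sum_{i<n}d_i+a_n-a_0,
\]
where $a_i$ is the volume of a homotopy from $\mathsf F$ on the $i$th fiber to the straight surface of $\varphi^i\rho$.
We subtract from $a_i$ its geometric value.

We parametrize straight simplices, and this homotopy, by barycenters of convex combinations of measures whose weights are squares of smooth functions.
Such simplices have the same faces as geodesic ones, hence the same volumes.
The Cauchy--Schwarz estimate bounds the Jacobian of the homotopy, so $|a_i|\le C$.
By the preceding paragraph, $d_i\to0$ implies $\varphi^i\rho\to\rho_\varphi$ and $a_i\to0$.
This proves (1).

For (2), some $d_i$ is at least $4\kappa_0$, where $\kappa_0>0$ depends only on $\cU$.
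Choose $\epsilon$ so that $d_i<\epsilon$ implies $|a_i|<\kappa_0/2$.
Extend the orbit by $l$ steps at each end, where $l\epsilon>2C$.
If the ends are close enough to $\rho_\varphi$, any such extension changes $c_n$ by less than $\kappa_0$.
If both extensions contain an index with $d_i<\epsilon$, apply the identity between those indices.
Otherwise apply it to the whole extended orbit, where the extra terms $d_i$ exceed $2C$ in total.
In either case $c_n\le-2\kappa_0$.
\end{proof}

\end{document}
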